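\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\bX}{\partial_\infty X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
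\DeclareMathOperator{\re}{Re}

\title[Horospherical Minkowski problem in nonpositive curvature]{The horospherical Minkowski problem and Brunn-Minkowski inequality\\ in spaces of nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minkowski's theorem describes the surface area measures of convex bodies in Euclidean space, and the Brunn-Minkowski inequality shows that these measures determine the bodies. We study both statements for intersections of horoballs in a Cartan-Hadamard manifold, whose area measures live on the ideal boundary. In every Cartan-Hadamard manifold, we prove that a finite measure with proper mean Busemann function is an area measure. No symmetry, regularity or normalizing constant is needed. In symmetric spaces of complex type, of any rank, we prove a Brunn-Minkowski inequality with its equality cases and solve the Minkowski problem completely: a measure is an area measure if and only if it has a barycenter and is nondegenerate, and it determines the body up to translations.
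\end{abstract}

\maketitle

\section{Introduction}
The Minkowski problem asks which finite Borel measures $\mu$ on the unit sphere $\bbS^n$ are surface area measures of convex bodies in $\bbR^{n+1}$. By the work of Minkowski, Aleksandrov, Fenchel and Jessen, these are exactly the measures that satisfy
\begin{equation}\label{eq-closing}
\int_{\bbS^n} z\,d\mu(z)=0
\end{equation}
and are not concentrated on a closed hemisphere. The body is unique up to translations, as one sees from the equality case of the Brunn-Minkowski inequality
\begin{equation}\label{eq-BM-Eucl}
V((1-t)K+tL)\geq V(K)^{1-t}V(L)^t .
\end{equation}
See \cite{Sch14} for these theorems and their history.

Neither statement has an obvious meaning on a curved manifold. Normal vectors at different points cannot be compared. If $(1-t)K+tL$ is defined by geodesic interpolation, then \eqref{eq-BM-Eucl} holds under nonnegative Ricci curvature \cite{CMS01}, but it fails for two distant balls in the hyperbolic space $\bbH^{n+1}$. Assouline and Klartag \cite{AK24} recovered it in $\bbH^2$ by interpolating along horocycles, and Assouline \cite{Ass26} extended this to magnetic geodesics, including horocycles in complex hyperbolic space.

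Another approach in $\bbH^{n+1}$ is to let horoballs play the role of half-spaces, see \cite{EGM09,ACW21}. On this basis Li and Xu \cite{LX22} developed a horospherical Brunn-Minkowski theory. In the smooth category, their prescribed area measure problem is the equation
\begin{equation}\label{eq-horo-Mink}
\det\Big(D^2\varphi-\frac{|D\varphi|^2}{2\varphi}\sigma+\frac12\Big(\varphi-\frac1\varphi\Big)\sigma\Big)=f\quad\text{on }\bbS^n,
\end{equation}
where $\sigma$ is the round metric and $\log\varphi$ is the horospherical support function. They solved it for even $f$ up to a multiplicative constant. Since there are no dilations, this constant cannot be scaled away. It was removed by degree theory in the work of Chen \cite{Che23} and of Hu, Li and Xu \cite{HLX24}, of which the following is the case $p=0$.

\begin{thmA}[\cite{Che23,HLX24}]
For each smooth, positive and even function $f$ on $\bbS^n$, there is a smooth, origin-symmetric, strictly horospherically convex domain in $\bbH^{n+1}$ that solves \eqref{eq-horo-Mink}.
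\end{thmA}

Even discrete measures were treated by Li, Wan and Xu \cite{LWX23}. For the area measures of lower order see \cite{HLX24,LW25,Zha26}. Theorem A leaves open what should replace \eqref{eq-closing} for data that are not even, and whether the solution is unique. One may also ask how much of the theory depends on constant curvature. Indeed, horoballs exist in every Cartan-Hadamard manifold, and horospherical convexity in this generality has recently become a tool in optimization \cite{Hir22,CK25}.

In this paper we address these questions. Let $X$ be a Cartan-Hadamard manifold, that is, a complete, simply connected manifold of nonpositive sectional curvature, of dimension $n+1\geq2$. Fix $o\in X$. For $\xi$ in the ideal boundary $\bX$, let $b_\xi$ be the Busemann function centered at $\xi$ with $b_\xi(o)=0$. Its sublevel sets are the horoballs centered at $\xi$. A \emph{horospherically convex body} (\emph{h-convex body}) is a compact intersection of horoballs with nonempty interior. The \emph{support function} of such a body $K$ is
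\[
u_K(\xi)=\max_{x\in K}b_\xi(x).
\]
At $\cH^n$-almost every $x\in\partial K$ there is an outer unit normal $\nu(x)$, and the \emph{horospherical Gauss map} $\cG_K(x)$ is the unique $\xi\in\bX$ with $\nabla b_\xi(x)=\nu(x)$. The \emph{area measure} of $K$ is
\[
S_K=(\cG_K)_*\big(\cH^n|_{\partial K}\big).
\]
Given a nonzero finite Borel measure $\mu$ on $\bX$, the \emph{horospherical Minkowski problem} is to find an h-convex body $K$ such that
\begin{equation}\label{eq-Mink}
S_K=\mu .
\end{equation}
In $\bbR^{n+1}$ this is the classical problem, and in $\bbH^{n+1}$ it is the weak form of \eqref{eq-horo-Mink}. Our conditions on $\mu$ involve the mean Busemann function
\[
\cB_\mu(x)=\int_{\bX}b_\xi(x)\,d\mu(\xi),
\]
which is convex on $X$.

\begin{assumption}\label{A-bary}
The measure $\mu$ has a barycenter. That is, $\cB_\mu$ attains its infimum, or equivalently $\int\nabla b_\xi(x)\,d\mu(\xi)=0$ at some point $x\in X$.
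\end{assumption}

\begin{assumption}\label{A-span}
For every geodesic ray $c$ in $X$ there is $\xi\in\supp\mu$ such that $b_\xi\circ c$ is not bounded above.
\end{assumption}

In $\bbR^{n+1}$ these are the two conditions of Minkowski's theorem. Both hold if $\cB_\mu$ is \emph{proper}, meaning that $\cB_\mu(x)\to+\infty$ as $d(o,x)\to\infty$. Barycenters of boundary measures were used by Douady and Earle \cite{DE86}. In symmetric spaces, properness of $\cB_\mu$ is the stability condition of Kapovich, Leeb and Millson \cite{KLM09}.

\begin{theorem}\label{thm-exist}
Let $X$ be a Cartan-Hadamard manifold and let $\mu$ be a nonzero finite Borel measure on $\bX$. Suppose that either
\begin{enumerate}
\item[(a)] $\cB_\mu$ is proper, or
\item[(b)] $X$ is a symmetric space and $\mu$ satisfies Assumptions \ref{A-bary} and \ref{A-span}.
\end{enumerate}
Then there is an h-convex body $K\subset X$ with $S_K=\mu$.
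\end{theorem}

\begin{remark}\label{rem-neg}
Suppose that the sectional curvature of $X$ is at most $-1$. Along a ray to $\eta\in\bX$, the function $b_\xi$ has asymptotic slope $1$ if $\xi\neq\eta$ and $-1$ if $\xi=\eta$. So $\cB_\mu$ has asymptotic slope $\mu(\bX)-2\mu(\{\eta\})$. Thus every measure whose atoms each carry less than half of the total mass is an area measure. In particular, \eqref{eq-horo-Mink} has a weak solution for every nonzero, nonnegative $f\in L^1(\bbS^n)$.
\end{remark}

We turn to uniqueness and to the necessity of the assumptions. For h-convex bodies $K,L$ and $t\in[0,1]$, define
\begin{equation}\label{eq-sum}
[K,L]_t=\big\{x\in X:\ b_\xi(x)\leq(1-t)u_K(\xi)+tu_L(\xi)\ \text{for all }\xi\in\bX\big\}.
\end{equation}
This set does not depend on $o$, and it equals $(1-t)K+tL$ in $\bbR^{n+1}$.

We say that $X$ is a \emph{symmetric space of complex type} if $X=G/U$ with a $G$-invariant metric, where $G$ is a connected complex reductive group and $U$ is a maximal compact subgroup. Examples are $\bbR^{n+1}=(\bbC^*)^{n+1}/(\bbS^1)^{n+1}$, the hyperbolic space $\bbH^3=SL_2(\bbC)/SU(2)$, the space $SL_N(\bbC)/SU(N)$ of positive Hermitian forms of determinant one, and $SO_N(\bbC)/SO(N)$. There is one irreducible space for each complex simple Lie algebra, and the class is closed under products.

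In a symmetric space, each geodesic $c:\bbR\to X$ of constant (possibly zero) speed determines a one-parameter group of transvections $\gamma_t$ with $\gamma_tc(s)=c(s+t)$. We call $\gamma_1$ a \emph{$\mu$-translation} if $b_\xi\circ c$ is affine for every $\xi\in\supp\mu$. Such an isometry fixes $\supp\mu$ pointwise. In $\bbR^{n+1}$, the $\mu$-translations are all the translations.

\begin{theorem}\label{thm-BM}
Let $X$ be a symmetric space of complex type. For all h-convex bodies $K,L\subset X$ and $0<t<1$,
\begin{equation}\label{eq-BM}
V([K,L]_t)\geq V(K)^{1-t}V(L)^t .
\end{equation}
Equality holds if and only if $L=\gamma K$ for an $S_K$-translation $\gamma$.
\end{theorem}

Together with Theorem \ref{thm-exist}, this leads to the full analogue of Minkowski's theorem.

\begin{theorem}\label{thm-Mink}
Let $X$ be a symmetric space of complex type and let $\mu$ be a nonzero finite Borel measure on $\bX$. The horospherical Minkowski problem \eqref{eq-Mink} has a solution if and only if $\mu$ satisfies Assumptions \ref{A-bary} and \ref{A-span}. If $K$ is a solution, then the solutions are exactly the images of $K$ under $\mu$-translations. In particular, the solution is unique if the barycenter of $\mu$ is unique.
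\end{theorem}

We add some comments on Theorems \ref{thm-BM} and \ref{thm-Mink}.
\begin{enumerate}
\item Unless $X$ is flat, \eqref{eq-BM} cannot be improved to the concavity of a positive power of the volume. Indeed, \eqref{eq-sum} interpolates the radii of concentric balls linearly, and their volumes grow exponentially.
\item In $\bbH^3$, the area measures are those described in Remark \ref{rem-neg} and those consisting of two equal atoms. So the constant $1/2$ in that remark is optimal.
\item In $SL_N(\bbC)/SU(N)$, the functions $Q\mapsto\log Q(v)$ with $|v|=1$ are multiples of Busemann functions, whose centers form a copy of $\bbC P^{N-1}$. A measure carried by it is an area measure if and only if some element of $SL_N(\bbC)$ maps it to a measure $\mu'$ for which $\int vv^*\,d\mu'$ is a multiple of the identity.
\item Outside complex type, and in particular in $\bbH^{n+1}$ with $n\neq2$, we prove only existence. We do not study the regularity of solutions. Nor do we prove the Brunn-Minkowski inequalities conjectured in \cite{LX22}, which compare bodies with geodesic balls.
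\end{enumerate}

The proof of Theorem \ref{thm-exist} is variational, in the tradition of Minkowski and Aleksandrov. To avoid a Lagrange multiplier, we first maximize the functional along each family of parallel bodies and then minimize the result, as in Nehari's method.

The link with complex analysis is that, in complex type, Busemann functions lift to plurisubharmonic functions on $G$. Once this is observed, inequality \eqref{eq-BM} follows from the complex Pr\'ekopa theorem of Berndtsson \cite{Ber98}, in the form for compact group actions due to Berman and Berndtsson \cite[Thm.~2.3]{BB17}; see also \cite{DZZ14,DHJ20}. Cordero-Erausquin \cite{Cor02} made a similar use of \cite{Ber98} for the unit balls of complex norms. Theorem \ref{thm-Mink} needs more: both uniqueness and the existence of a barycenter rest on the equality case for nonsmooth bodies. This is settled by a rigidity theorem (Theorem \ref{thm-rigid}), which is analogous to Berndtsson's theorem for Fano manifolds \cite{Ber15}. We prove it by a different argument, based on second moments in a faithful representation of $G$.

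Section \ref{sec-prelim} contains the facts on h-convex bodies and symmetric spaces that we need. Section \ref{sec-est} introduces the functional and gives the compactness and nondegeneracy estimates. Section \ref{sec-Prek} proves a Pr\'ekopa type lemma, from which the rigidity theorem is deduced in Section \ref{sec-rigid}. Theorems \ref{thm-exist}--\ref{thm-Mink} are proved in Section \ref{sec-proofs}.

\section{Preliminaries}\label{sec-prelim}
\subsection{Horospherically convex bodies}
We use the following standard facts, see \cite{BH99,Ebe96,HI77}. Each $b_\xi$ is convex and of class $C^2$, and $-\nabla b_\xi(x)$ is the unit vector at $x$ pointing to $\xi$. Both $b_\xi(x)$ and $\nabla b_\xi(x)$ are continuous in $(x,\xi)$. Moreover,
\begin{equation}\label{eq-Bus}
\max_{\overline B(x,s)}b_\xi=b_\xi(x)+s,\qquad \max_{\xi\in\bX}b_\xi(x)=d(o,x).
\end{equation}
For an isometry $\gamma$, the function $b_{\gamma\xi}\circ\gamma-b_\xi$ is constant. The nearest point projection onto a closed convex set is $1$-Lipschitz. For $p\in X$ and $0<\lambda<1$, the diffeomorphism
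\begin{equation}\label{eq-contr}
h_{p,\lambda}(x)=\exp_p\big((1-\lambda)\exp_p^{-1}x\big)
\end{equation}
is $(1-\lambda)$-Lipschitz. A geodesic sphere of radius $r$ has area at least $\omega_nr^n$, where $\omega_n=|\bbS^n|$.

We equip $C(\bX)$ with the supremum norm. For $u\in C(\bX)$ put
\[
\phi_u(x)=\max_{\xi\in\bX}\big(b_\xi(x)-u(\xi)\big),\qquad K[u]=\{\phi_u\leq0\}.
\]
The function $\phi_u$ is convex and $1$-Lipschitz, and it is proper by \eqref{eq-Bus}. Its gradient has length one wherever it exists, so its level sets have measure zero. By \eqref{eq-Bus},
\begin{equation}\label{eq-inner}
K[u-s]=\{x:\ \overline B(x,s)\subset K[u]\}\qquad(s\geq0),
\end{equation}
and the interior of $K[u]$ is $\{\phi_u<0\}$. Every h-convex body satisfies $K=K[u_K]$. For an isometry $\gamma$ we have $K[u_{\gamma K}+t]=\gamma K[u_K+t]$ for all $t\in\bbR$, and $S_{\gamma K}=\gamma_*S_K$.

The next lemma extends Aleksandrov's variational formula.

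\begin{lemma}\label{lem-var}
Let $u\in C(\bX)$ and suppose that $K=K[u]$ has nonempty interior. If $f_j\to f$ in $C(\bX)$ and $\eps_j\downarrow0$, then
\begin{equation}\label{eq-var}
\lim_{j\to\infty}\frac{V(K[u+\eps_jf_j])-V(K)}{\eps_j}=\int_{\bX}f\,dS_K .
\end{equation}
Moreover,
\begin{equation}\label{eq-supp}
K=\{x:\ b_\xi(x)\leq u(\xi)\text{ for all }\xi\in\supp S_K\},
\end{equation}
and $S_K$ satisfies Assumption \ref{A-span}.
\end{lemma}

\begin{proof}
Choose $p$ with $\phi_u(p)=-2\delta<0$ and $R$ with $K[u+\delta]\subset B(p,R)$. Let $\|w-u\|\leq\delta$ and let $\theta\in T_pX$ be a unit vector. The convex function $r\mapsto\phi_w(\exp_pr\theta)$ has exactly one positive zero $\rho_w(\theta)$, and from there on its slope is at least $\kappa=\delta/R$. Hence $\rho_w$ is Lipschitz in $\theta$ and $|\rho_w-\rho_u|\leq\kappa^{-1}\|w-u\|$.

Let $\rho_u$ be differentiable at $\theta$, and put $x=\exp_p\rho_u(\theta)\theta$. If $b_\xi(x)=u(\xi)$, then $x$ is a maximum point of $b_\xi$ on $K$, so $\nabla b_\xi(x)=\nu(x)$. Thus the maximum that defines $\phi_u(x)$ is attained only at $\xi=\cG_K(x)$. By the convexity of this $b_\xi$, we have $\langle\nu,\partial_r\rangle\geq\kappa$ at $x$. Since the maximizer is unique, for each $a\in\bbR$,
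\[
\phi_{u+\eps_jf_j}\big(\exp_p(\rho_u(\theta)+\eps_ja)\theta\big)=\eps_j\big(a\langle\nu,\partial_r\rangle-f(\cG_K(x))\big)+o(\eps_j).
\]
Therefore $(\rho_{u+\eps_jf_j}-\rho_u)/\eps_j$ converges boundedly and almost everywhere to $f(\cG_K)/\langle\nu,\partial_r\rangle$. If $dV=\mathcal J(r,\theta)\,dr\,d\theta$ in polar coordinates at $p$, then $d\cH^n=\mathcal J(\rho_u,\theta)\langle\nu,\partial_r\rangle^{-1}d\theta$ on $\partial K$. Now \eqref{eq-var} follows by dominated convergence.

Let $y=\exp_pr\theta\notin K$, so that $r>\rho_u(\theta)$. For almost every direction $\theta'$, the Gauss image $\xi'$ of $\exp_p\rho_u(\theta')\theta'$ lies in $\supp S_K$. For such $\theta'$ near $\theta$,
\[
b_{\xi'}(\exp_pr\theta')-u(\xi')\geq\kappa\,(r-\rho_u(\theta')).
\]
Letting $\theta'\to\theta$ gives $\xi\in\supp S_K$ with $b_\xi(y)>u(\xi)$, which proves \eqref{eq-supp}.

Finally, suppose that every $b_\xi$ with $\xi\in\supp S_K$ is bounded above on some fixed ray. Then these functions are nonincreasing on the asymptotic ray from $p$. By \eqref{eq-supp} that ray lies in the compact set $K$, which is impossible.
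\end{proof}

We write $|\partial K|=\cH^n(\partial K)$, and we denote the closed $s$-neighborhood of a set $C$ by $C^s$.

\begin{lemma}\label{lem-area}
Let $K\subset L$ be compact convex sets with nonempty interior. Then $|\partial K|\leq|\partial L|$, with strict inequality if $K$ lies in the interior of $L$. Also $s|\partial K|\leq V(K^s)$ for $s>0$.
\end{lemma}

\begin{proof}
Let $C\supset K$ be any compact set. Every outer normal ray of $K$ meets $\partial C$, so the projection onto $K$ maps $\partial C$ onto $\partial K$. Hence $|\partial K|\leq\cH^n(\partial C)$. The choice $C=L$ gives the first claim. If $K$ lies in the interior of $L$, take $C=h_{p,\lambda}(L)$ with $p\in K$ and $\lambda$ small, to get $|\partial K|\leq(1-\lambda)^n|\partial L|$. For the last claim, take $C=K^r$ with $0<r<s$ and use the coarea formula.
\end{proof}

\subsection{Symmetric spaces}
Let $X$ be a symmetric Cartan-Hadamard manifold, and identify $T_oX$ with the space $\fp$ of infinitesimal transvections at $o$. Let $Z_\xi\in\fp$ be the unit vector pointing to $\xi$. The Jacobi operator of $Z_\xi$ is $-(\ad Z_\xi)^2$, and it is parallel along the ray to $\xi$. Hence the Hessian of $b_\xi$ at $o$ is the nonnegative square root of $(\ad Z_\xi)^2|_{\fp}$.

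\begin{lemma}\label{lem-flat}
For $Y\in\fp$ and $\xi\in\bX$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\nabla^2b_\xi(Y,Y)=0$ at $o$;
\item[(ii)] $[Y,Z_\xi]=0$;
\item[(iii)] $b_\xi$ is affine on the whole geodesic $t\mapsto\exp(tY)o$.
\end{enumerate}
In this case the transvections $\gamma_t=\exp(tY)$ fix $\xi$, and
\begin{equation}\label{eq-transl}
b_\xi\circ\gamma_t=b_\xi-t\langle Y,Z_\xi\rangle\quad\text{on }X .
\end{equation}
\end{lemma}

\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by the formula for the Hessian. If (ii) holds, then $Y$ and $Z_\xi$ are tangent to a common flat. On this flat $b_\xi$ is affine and $\gamma_t$ is a translation. This gives (iii) and $\gamma_t\xi=\xi$. Thus $b_\xi\circ\gamma_t-b_\xi$ is constant, and evaluation at $o$ gives \eqref{eq-transl}.
\end{proof}

The lemma applies at every point of $X$, because a change of base point alters each $b_\xi$ only by a constant.

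Now let $X=G/U$ be of complex type, with $o=U$. Then $\mathfrak g=\fu\oplus\fp$ and $\fp=i\fu$. We identify functions on $X$ with right $U$-invariant functions on $G$, which we simply call \emph{invariant}. The group $G$ is a Stein manifold with a bi-invariant holomorphic volume form $\Omega$. A multiple of $\Omega\wedge\overline\Omega$ is the Haar measure $dg$ that projects to the volume measure of $X$. By a \emph{representation} $E$ we mean a finite dimensional holomorphic representation of $G$ with a $U$-invariant Hermitian norm. For $x=go$,
\[
Q_x(v)=|g^{-1}v|^2
\]
is a well-defined positive Hermitian form on $E$.

\begin{lemma}\label{lem-psh}
For each $\xi\in\bX$, the function $g\mapsto b_\xi(go)$ is plurisubharmonic on $G$.
\end{lemma}

\begin{proof}
We use the classical description of Busemann functions by highest weight vectors. Choose a maximal abelian subspace $\fa\subset\fp$ and a closed Weyl chamber in $\fa$ containing $Z_\xi$. Let $G=N\exp(\fa)U$ be the corresponding Iwasawa decomposition. Then
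\[
b_\xi(y\exp(Z)o)=-\langle Z_\xi,Z\rangle\qquad(y\in N,\ Z\in\fa).
\]
The inner product on $\fa$ is invariant under the Weyl group, so the functional $\langle Z_\xi,\cdot\rangle$ is dominant. Suppose first that it equals $a\lambda$, where $a>0$ and $\lambda$ is the highest weight of an irreducible representation. A unit highest weight vector $v$ is fixed by $N$. Hence $|g^{-1}v|=e^{-\lambda(Z)}$ for $g\in N\exp(Z)U$, and $b_\xi(go)=a\log|g^{-1}v|$ is plurisubharmonic. Such directions $Z_\xi$ are dense in the chamber, and the general case follows by locally uniform convergence.
\end{proof}

\section{A priori estimates}\label{sec-est}
In this section $X$ and $\mu$ satisfy (a) or (b) of Theorem \ref{thm-exist}, and $m=\mu(\bX)$. For $u\in C(\bX)$ set
\[
v_u(t)=V(K[u+t]),\qquad t_0(u)=\min_X\phi_u .
\]
The function $v_u$ is continuous and vanishes for $t\leq t_0(u)$. For $t>t_0(u)$, the body $K[u+t]$ contains a ball of radius $t-t_0(u)$. By Lemmas \ref{lem-var} and \ref{lem-area}, on this interval
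\begin{equation}\label{eq-vprime}
v_u'(t)=|\partial K[u+t]|\geq\omega_n(t-t_0(u))^n,\qquad v_u'\text{ is strictly increasing}.
\end{equation}
We define
\begin{equation}\label{eq-J}
J(u)=\max_{t\in\bbR}\Big(\int(u+t)\,d\mu-v_u(t)\Big).
\end{equation}
By \eqref{eq-vprime}, the maximum is attained at the single point
\[
t(u)=\inf\{t>t_0(u):\ |\partial K[u+t]|\geq m\}.
\]
The inclusion $K[u+t]\subset K[w+t+\|u-w\|]$ and Lemma \ref{lem-area} give
\begin{equation}\label{eq-Lip}
|t(u)-t(w)|\leq\|u-w\|,\qquad|J(u)-J(w)|\leq2m\|u-w\|.
\end{equation}
Adding a constant to $u$ does not change $J(u)$, so we may normalize $t(u)=0$. Then $v_u'\leq m$ on $(t_0(u),0)$. By \eqref{eq-vprime} we get $\omega_n|t_0(u)|^n\leq m$, and hence
\begin{equation}\label{eq-vol}
V(K[u])\leq m\,(m/\omega_n)^{1/n}\qquad\text{if }t(u)=0 .
\end{equation}

\begin{lemma}[Compactness]\label{lem-compact}
The functional $J$ attains its infimum on $C(\bX)$.
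\end{lemma}

\begin{proof}
Let $u_j$ be a minimizing sequence with $t(u_j)=0$. Put $K_j=K[u_j+1]$, which is an h-convex body with $u_{K_j}\leq u_j+1$. By \eqref{eq-inner}, $K[u_{K_j}+t]=K[u_j+1+t]$ for $t\leq0$. Therefore $t(u_{K_j})=-1$ and
\[
J(u_{K_j})=\int(u_{K_j}-1)\,d\mu-V(K[u_j])\leq J(u_j).
\]
So $u_{K_j}$ is again a minimizing sequence, and \eqref{eq-vol} yields
\begin{equation}\label{eq-mean}
\max_{K_j}\cB_\mu\leq\int u_{K_j}\,d\mu\leq C .
\end{equation}
It suffices to show that the $K_j$ can be taken in a fixed compact set. The functions $u_{K_j}$ are then bounded and equicontinuous, and a limit of a subsequence is a minimizer by \eqref{eq-Lip}. In case (a) the required bound is immediate from \eqref{eq-mean}.

In case (b) we may assume that $o$ is a barycenter, that is, $\int Z_\xi\,d\mu=0$. Let
\[
\fp_0=\{Y\in\fp:\ [Y,Z_\xi]=0\text{ for all }\xi\in\supp\mu\}.
\]
This is a Lie triple system, so $X_0=\exp(\fp_0)o$ is a complete totally geodesic submanifold. For $Y\in\fp_0$, the transvection $\exp Y$ preserves $X_0$. By \eqref{eq-transl}, replacing $K_j$ by $\exp(Y)K_j$ changes neither $\int u_{K_j}d\mu$ nor $J(u_{K_j})$. We may therefore assume that $K_j$ contains a point $x_j$ whose nearest point in $X_0$ is $o$. Thus $x_j\in\exp(\fp_0^\perp)o$.

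For a unit vector $W\in\fp_0^\perp$, the convex function $s\mapsto\cB_\mu(\exp(sW)o)$ vanishes at $0$ together with its first derivative. Its second derivative at $0$ is positive by Lemma \ref{lem-flat}. By compactness there is $\delta>0$, independent of $W$, such that $\cB_\mu(\exp(sW)o)\geq\delta s$ for $s\geq1$. Hence the points $x_j$ are bounded by \eqref{eq-mean}, and so $u_{K_j}\geq-C$.

Suppose that $y_j\in K_j$ and $d_j=d(o,y_j)\to\infty$ along a subsequence. We may assume that the unit speed geodesics $c_j$ from $o$ to $y_j$ converge to a ray $c$. By Assumption \ref{A-span}, there are $\xi_0\in\supp\mu$ and $s>0$ with $b_{\xi_0}(c(s))>1$. Then $b_\xi(c_j(s))\geq1$ for large $j$ and all $\xi$ in a fixed neighborhood of $\xi_0$. By convexity, $u_{K_j}(\xi)\geq b_\xi(y_j)\geq d_j/s$ on this neighborhood. Hence $\int u_{K_j}d\mu\to\infty$, contrary to \eqref{eq-mean}.
\end{proof}

The maximum in \eqref{eq-J} can occur at a set with empty interior, as it does for a large flat disc in $\bbR^{n+1}$. We show that this does not happen at a minimizer.

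\begin{lemma}[Nondegeneracy]\label{lem-nondeg}
Let $u$ minimize $J$, with $t(u)=0$. Then $K=K[u]$ has nonempty interior and $|\partial K|=m$.
\end{lemma}

\begin{proof}
If $t_0(u)<0$, then $K$ has nonempty interior and $|\partial K|=v_u'(0)=m$. Suppose instead that $t_0(u)=0$. Then $K$ is nonempty, $J(u)=\int u\,d\mu$, and
\begin{equation}\label{eq-deg}
|\partial K[u+t]|\geq m,\qquad v_u(t)\geq mt\qquad(t>0).
\end{equation}

Fix $p\in K$ and put $u_\lambda(\xi)=(1-\lambda)u(\xi)+\lambda b_\xi(p)$ for small $\lambda>0$. By the convexity of Busemann functions, the map \eqref{eq-contr} sends $K[u+t]$ into $K[u_\lambda+t]$ for $t\geq0$. Its Jacobian is at least $1-C\lambda$ on $K[u+1]$. Thus \eqref{eq-deg} gives
\[
mt-v_{u_\lambda}(t)\leq Cm\lambda\max\{t,0\}\qquad(t\leq1).
\]
Since $t(u_\lambda)=O(\lambda)$ by \eqref{eq-Lip}, it follows that
\[
J(u)\leq J(u_\lambda)\leq J(u)-\lambda\int\big(u(\xi)-b_\xi(p)\big)\,d\mu(\xi)+O(\lambda^2).
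\]
The integrand is continuous and nonnegative, so it vanishes on $\supp\mu$. As $p\in K$ was arbitrary, every $b_\xi$ with $\xi\in\supp\mu$ is constant on $K$.

Fix $p\in K$ again, and let $W\subset T_pX$ be the linear span of $\exp_p^{-1}K$. Since $K$ is convex, $W$ is orthogonal to $\nabla b_\xi(p)$ for all $\xi\in\supp\mu$. We claim that $\dim W\leq n-1$. In case (a), the contrary would force $\supp\mu$ to consist of endpoints of one geodesic through $p$. Then $\cB_\mu$ would be affine on that geodesic, hence not proper. In case (b) we have $W=0$. Indeed, if $K$ contained a segment, then by Lemma \ref{lem-flat} all $b_\xi$ with $\xi\in\supp\mu$ would be constant on its full extension, contrary to Assumption \ref{A-span}.

So $K$ is a compact subset of a submanifold of codimension at least two, and $V(K^{2s})=O(s^2)$ as $s\to0$. For each $s>0$ there is $t>0$ with $K[u+t]\subset K^s$. By \eqref{eq-deg} and Lemma \ref{lem-area},
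\[
sm\leq s\,|\partial K[u+t]|\leq V(K^{2s})=O(s^2),
\]
which is a contradiction.
\end{proof}

\section{A Pr\'ekopa type lemma}\label{sec-Prek}
In this section and the next, $X=G/U$ is of complex type. For $R>0$ let
\[
D_R=\{g\in G:\ d(o,go)<R\}.
\]
This open set is connected, relatively compact and right $U$-invariant. It is Stein, because $d(o,go)$ is plurisubharmonic by \eqref{eq-Bus} and Lemma \ref{lem-psh}.

We use H\"ormander's $L^2$ estimate for forms of top holomorphic degree \cite[Ch.~VIII, Thm.~6.1]{Dem12}, in the following form. Let $\Phi$ be smooth and strictly plurisubharmonic near $\overline{D_R}$. If $f$ is smooth on $D_R$, square integrable, and orthogonal to the holomorphic functions in $L^2(D_R,e^{-\Phi}dg)$, then
\begin{equation}\label{eq-Horm}
\int_{D_R}|f|^2e^{-\Phi}dg\leq\int_{D_R}|\bar\partial f|_\Phi^2\,e^{-\Phi}dg .
\end{equation}
Here $|\cdot|_\Phi$ is the norm defined by the inverse of the complex Hessian of $\Phi$.

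If $H$ is a positive Hermitian form on $E$, we write $H^*$ for the dual form on $E^*$. The next lemma is an equivariant case of Berndtsson's theorem on the positivity of direct images \cite{Ber09}; compare \cite{BB17,DZZ14,DHJ20}. We include its short proof, which follows his argument.

\begin{lemma}[Pr\'ekopa type lemma]\label{lem-Prek}
Let $\Delta\subset\bbC$ be open, and let $\Phi$ be a continuous, invariant, plurisubharmonic function on $D_{R+1}\times\Delta$. For a representation $E$ define
\[
H_\tau(v)=\int_{D_R}|g^{-1}v|^2e^{-\Phi(g,\tau)}dg,\qquad v\in E,\ \tau\in\Delta .
\]
Then $\log H_\tau^*(w(\tau))$ is subharmonic for every holomorphic map $w:\Delta\to E^*\setminus\{0\}$.
\end{lemma}

\begin{proof}
The assertion is local in $\tau$ and is preserved under locally uniform limits of $\Phi$. Convolve $\Phi$ over left translations in $g$ and translations in $\tau$, and add $\eps(\|g\|^2+|\tau|^2)$, where $\|g\|$ is the Hilbert-Schmidt norm in a faithful representation. We may thus assume that $\Phi$ is smooth, invariant and strictly plurisubharmonic near $\overline{D_R}\times\Delta$.

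Fix $\tau$. Let $P$ be the orthogonal projection of $L^2(D_R,e^{-\Phi}dg;E)$ onto its subspace of holomorphic maps. The group $U$ acts unitarily on this Hilbert space by $(k\cdot F)(g)=kF(gk)$, and the action commutes with $P$. Suppose that a holomorphic map $F$ is fixed by $U$. Then $gF(g)$ is holomorphic and is annihilated by the left-invariant vector fields from $\fu$. It is therefore annihilated by those from $\mathfrak g=\fu\oplus i\fu$, and so it is constant. Thus the $U$-fixed holomorphic maps are exactly the maps $F_v(g)=g^{-1}v$ with $v\in E$.

Since $\Phi_\tau F_v$ is fixed by $U$, we conclude that $P(\Phi_\tau F_v)$ is also its orthogonal projection onto $\{F_{v'}:v'\in E\}$. Hence, in the Hermitian bundle $(\Delta\times E,H)$, the Chern derivative of the constant section $v$ corresponds to $-P(\Phi_\tau F_v)$. The curvature of this bundle, evaluated on $v$, is therefore
\[
\|P(\Phi_\tau F_v)\|^2-\partial_\tau\partial_{\bar\tau}H_\tau(v)
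=\int_{D_R}\Phi_{\tau\bar\tau}|F_v|^2e^{-\Phi}dg-\|\Phi_\tau F_v-P(\Phi_\tau F_v)\|^2 .
\]
Apply \eqref{eq-Horm} to each component of $\Phi_\tau F_v-P(\Phi_\tau F_v)$. The right hand side is then at least
\[
\int_{D_R}\big(\Phi_{\tau\bar\tau}-|\bar\partial_g\Phi_\tau|_\Phi^2\big)|F_v|^2e^{-\Phi}dg .
\]
The expression in parentheses is a Schur complement in the complex Hessian of $\Phi$ in $(g,\tau)$, so it is positive. Consequently the dual bundle has negative curvature, and the logarithms of the norms of its holomorphic sections are subharmonic.
\end{proof}

Let $K,L$ be h-convex bodies, and write
\[
u_t=(1-t)u_K+tu_L,\qquad K_t=K[u_t]=[K,L]_t\qquad(0\leq t\leq1).
\]
If $x_t$ is a geodesic from an interior point of $K$ to an interior point of $L$, then
\[
\phi_{u_t}(x_t)\leq(1-t)\phi_{u_0}(x_0)+t\phi_{u_1}(x_1)<0 .
\]
So each $K_t$ is an h-convex body. Its indicator function depends continuously on $t\in[0,1]$ in $L^1(X)$, since $\{\phi_{u_t}=0\}$ has measure zero. Fix $R$ such that all $K_t$ lie in $B(o,R)$. From now on $\tau$ ranges over the strip $\Sigma=\{0<\re\tau<1\}$, and $t=\re\tau$. A \emph{test function} over an open set $\Delta\subset\Sigma$ is a continuous, invariant, plurisubharmonic function on $D_{R+1}\times\Delta$.

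\begin{lemma}\label{lem-bodies}
For every test function $\chi$ over $\Delta$, the conclusion of Lemma \ref{lem-Prek} holds for the forms
\[
H_\tau(v)=\int_{K_t}Q_x(v)\,e^{-\chi(x,\tau)}\,dV(x).
\]
In particular, $\log V(K_t)$ is concave on $[0,1]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-psh}, $\phi_{u_t}(go)$ is a supremum of plurisubharmonic functions of $(g,\tau)$. It is continuous, so it is plurisubharmonic. Apply Lemma \ref{lem-Prek} to
\[
\Phi_j=\chi+j\max\{\phi_{u_t},0\}.
\]
As $j\to\infty$, the resulting forms decrease to $H_\tau$, which is positive definite and continuous in $\tau$. The convergence is locally uniform by Dini's theorem, and the first claim follows. For the trivial representation and $\chi=0$, it says that $-\log V(K_t)$ is subharmonic on $\Sigma$. This function depends only on $t$, so it is convex.
\end{proof}

\section{Rigidity theorem}\label{sec-rigid}
We keep the notation of Section \ref{sec-Prek} and determine when $\log V(K_t)$ is affine.

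\begin{theorem}[Rigidity theorem]\label{thm-rigid}
If $\log V(K_t)$ is affine on $[0,1]$, then there is a geodesic in $X$, possibly constant, whose transvections $\gamma_t$ satisfy $K_t=\gamma_tK$ for all $t\in[0,1]$.
\end{theorem}

Assume for the rest of this section that $\log V(K_t)$ is affine. Let $\nu_t$ be the volume measure on $K_t$, normalized to have mass one.

\begin{lemma}\label{lem-sub}
For every test function $\chi$ over $\Delta$, the function $\tau\mapsto\int\chi(\cdot,\tau)\,d\nu_t$ is subharmonic on $\Delta$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-bodies} to $\eps\chi$ and the trivial representation. Since $\log V(K_t)$ is harmonic in $\tau$, the function $-\eps^{-1}\log\int e^{-\eps\chi}d\nu_t$ is subharmonic. As $\eps\downarrow0$ it converges locally uniformly to $\int\chi\,d\nu_t$.
\end{proof}

Fix a faithful representation $E$, of dimension $q$, and consider the forms $M_t=\int Q_x\,d\nu_t(x)$. Choose a basis $v_1,\dots,v_q$ of $E$ that is orthonormal for $M_0$ and orthogonal for $M_1$. Write $M_1(v_i)=e^{2a_i}$ and $\Lambda=\operatorname{diag}(a_1,\dots,a_q)$. We identify Hermitian forms with their matrices in this basis. Define the holomorphic map
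\[
\Theta:G\times\bbC\to E^q,\qquad\Theta(g,\tau)=\big(e^{-\tau a_1}g^{-1}v_1,\dots,e^{-\tau a_q}g^{-1}v_q\big).
\]
Let $\Gamma(x,\tau)$ be the Gram matrix of these $q$ vectors. It depends on $g$ only through $x=go$, and for real $t$ we have $\Gamma(x,t)=e^{-t\Lambda}Q_xe^{-t\Lambda}$.

\begin{lemma}\label{lem-moment}
For all $\tau\in\Sigma$ we have $\int|\Theta(\cdot,\tau)|^2d\nu_t=q$.
\end{lemma}

\begin{proof}
Put $N_t=e^{-t\Lambda}M_te^{-t\Lambda}$. This matrix is continuous on $[0,1]$, and $N_0=N_1=I$. If $v_i^*$ is the dual basis, then
\[
\tr N_t=\int|\Theta(\cdot,\tau)|^2d\nu_t,\qquad\tr N_t^{-1}=\sum_{i=1}^qM_t^*\big(e^{\tau a_i}v_i^*\big).
\]
The first function is subharmonic by Lemma \ref{lem-sub}. For the second, note that $M_t^*=V(K_t)H_\tau^*$, where $H_\tau$ is the form in Lemma \ref{lem-bodies} with $\chi=0$. So each term of the sum has a subharmonic logarithm. Both traces are thus convex in $t$, and hence at most $q$. On the other hand, $\tr N+\tr N^{-1}\geq2q$ for every positive definite Hermitian matrix $N$ of size $q$. Therefore both traces equal $q$.
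\end{proof}

This identity allows us to add any multiple of $|\Theta|^2$ to a test function at no cost.

\begin{lemma}\label{lem-law}
The image of $\nu_t$ under the map $x\mapsto e^{-t\Lambda}Q_xe^{-t\Lambda}$ does not depend on $t\in[0,1]$.
\end{lemma}

\begin{proof}
Let $h$ be a smooth real function of Hermitian $q\times q$ matrices, and put
\[
\eta(\tau)=\int h(\Gamma(x,\tau))\,d\nu_t(x).
\]
For $z\in E^q$, let $\tilde h(z)$ be the value of $h$ at the Gram matrix of $z$. Fix a disc $\Delta\Subset\Sigma$ and a ball in $E^q$ that contains $\Theta(D_{R+1}\times\Delta)$. Let $\ell(\tau)$ be either $1$ or $\re\tau$, and let $\delta>0$. For $z$ in this ball and $\tau\in\Delta$, consider
\[
\Psi_\pm(z,\tau)=\pm\ell(\tau)\tilde h(z)+\delta|\tau|^2+C|z|^2 .
\]
Since $\ell$ is harmonic, the Levi form of $\Psi_\pm$ on a vector $(\zeta,\alpha)\in E^q\times\bbC$ is at least
\[
\delta|\alpha|^2-C_1|\alpha||\zeta|+(C-C_1)|\zeta|^2,
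\]
where $C_1$ does not depend on $C$. For $C$ large this is nonnegative, and then $\Psi_\pm(\Theta(g,\tau),\tau)$ is a test function over $\Delta$. By Lemmas \ref{lem-sub} and \ref{lem-moment}, the function $\pm\ell\eta+\delta|\tau|^2+Cq$ is subharmonic. Dropping the constant and letting $\delta\to0$, we see that $\ell\eta$ is harmonic.

Thus $\eta$ and $t\eta$ are both harmonic on $\Sigma$. The Laplacian of $t\eta$ is then $2\partial_t\eta$, so $\partial_t\eta=0$. By continuity, $\eta$ is constant on $[0,1]$. Since $h$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid} (Rigidity theorem)]
Let $\cP$ be the symmetric space of positive Hermitian forms on $E$, and define $\iota:X\to\cP$ by $\iota(x)=Q_x$. The representation is faithful, and $\fp$ acts on $E$ by self-adjoint operators. So $\iota$ is a $G$-equivariant diffeomorphism onto a complete totally geodesic submanifold. It maps the geodesic $g\exp(tZ)o$, where $Z\in\fp$, to a geodesic of $\cP$. In both spaces the transvections along this geodesic are given by $g\exp(tZ)g^{-1}$.

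The maps $T_t(Q)=e^{t\Lambda}Qe^{t\Lambda}$ are the transvections of $\cP$ along the geodesic $\beta(t)=e^{2t\Lambda}$. Comparing the supports of the measures in Lemma \ref{lem-law}, we obtain
\begin{equation}\label{eq-supports}
\iota(K_t)=T_t\,\iota(K)\qquad(0\leq t\leq1).
\end{equation}
The complete totally geodesic submanifolds $T_t\iota(X)$ and $\iota(X)$ have the same dimension, and by \eqref{eq-supports} they share a relatively open set. They therefore coincide for $t\in[0,1]$, and hence for all $t\in\bbR$.

The nearest point projection $\pi:\cP\to\iota(X)$ thus commutes with $T_t$. Put $\beta_1=\pi\circ\beta$, so that $\beta_1(t)=T_t\beta_1(0)$. Since $\pi$ is $1$-Lipschitz,
\[
d(\beta_1(s),\beta_1(t))\leq d(\beta(s),\beta(t)).
\]
The right hand side is the minimal displacement of $T_{t-s}$, so equality holds. Hence $\beta_1$ is a geodesic in $\iota(X)$ parallel to $\beta$. Parallel geodesics in $\cP$ lie in a common flat and have the same transvections. So $T_t\circ\iota=\iota\circ\gamma_t$, where $\gamma_t$ are the transvections of $X$ along $\iota^{-1}\circ\beta_1$. Now \eqref{eq-supports} gives $K_t=\gamma_tK$.
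\end{proof}

\section{Proofs of Theorems \ref{thm-exist}, \ref{thm-BM} and \ref{thm-Mink}}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
By Lemma \ref{lem-compact}, $J$ has a minimizer $u$, which we normalize by $t(u)=0$. By Lemma \ref{lem-nondeg}, $K=K[u]$ is an h-convex body, and $S_K$ has the same total mass as $\mu$. Let $f\in C(\bX)$. By \eqref{eq-Lip}, there is a sequence $\eps_j\downarrow0$ such that $a_j=t(u+\eps_jf)/\eps_j$ converges to some $a\in\bbR$. Lemma \ref{lem-var}, applied with $f_j=f+a_j$, gives
\[
0\leq\lim_{j\to\infty}\frac{J(u+\eps_jf)-J(u)}{\eps_j}=\int(f+a)\,d(\mu-S_K)=\int f\,d(\mu-S_K).
\]
The same holds for $-f$, so $S_K=\mu$.
\end{proof}

From now on $X$ is of complex type. We first derive the analogue of Minkowski's first inequality.

\begin{lemma}\label{lem-Mink}
Let $K,L$ be h-convex bodies and $\mu=S_K$. Then
\begin{equation}\label{eq-first}
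\int(u_L-u_K)\,d\mu\geq V(K)\log\frac{V(L)}{V(K)} .
\end{equation}
If equality holds, then $L=\gamma K$ for a $\mu$-translation $\gamma$.
\end{lemma}

\begin{proof}
The function $\log V(K_t)$ is concave by Lemma \ref{lem-bodies}. By Lemma \ref{lem-var}, its right derivative at $0$ is $V(K)^{-1}\int(u_L-u_K)\,d\mu$. This proves \eqref{eq-first}, with equality if and only if $\log V(K_t)$ is affine.

Suppose that equality holds. By Theorem \ref{thm-rigid}, $L=\gamma_1K$, where $\gamma_t$ are the transvections along a geodesic $c$. In particular $V(L)=V(K)$ and $\int(u_L-u_K)\,d\mu=0$. For $f\in C(\bX)$ and small $\eps>0$, apply \eqref{eq-first} to the body $K[u_L+\eps f]$, whose support function is at most $u_L+\eps f$. This gives
\[
\eps\int f\,d\mu\geq V(L)\log\frac{V(K[u_L+\eps f])}{V(L)}=\eps\int f\,dS_L+o(\eps).
\]
Since $f$ is arbitrary, $\mu=S_L=(\gamma_1)_*\mu$.

Put $\psi_\xi(s)=(b_\xi\circ c)'(s)$. This function is nondecreasing in $s$ and continuous in $\xi$, and it satisfies $\psi_{\gamma_1\xi}(s+1)=\psi_\xi(s)$. The invariance of $\mu$ gives
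\[
\int\big(\psi_\xi(s+1)-\psi_\xi(s)\big)\,d\mu(\xi)=0\qquad\text{for all }s .
\]
Hence $\psi_\xi$ is constant for every $\xi\in\supp\mu$, and $\gamma_1$ is a $\mu$-translation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-BM}]
Inequality \eqref{eq-BM} follows from Lemma \ref{lem-bodies}. If equality holds for one $t\in(0,1)$, then $\log V(K_t)$ is affine. So equality holds in \eqref{eq-first}, and $L$ is the image of $K$ under an $S_K$-translation.

Conversely, let $L=\gamma_1K$ for an $S_K$-translation $\gamma_1$. By \eqref{eq-transl}, $(1-t)u_K+tu_L=u_{\gamma_tK}$ on $\supp S_K=\supp S_{\gamma_tK}$. Then \eqref{eq-supp} gives $[K,L]_t\subset\gamma_tK$. Thus $V([K,L]_t)\leq V(K)=V(L)$, and equality holds in \eqref{eq-BM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Mink}]
The two assumptions are sufficient by Theorem \ref{thm-exist}, and Assumption \ref{A-span} is necessary by Lemma \ref{lem-var}. Let $K$ be an h-convex body with $S_K=\mu$, and put $m=\mu(\bX)$. It remains to prove the uniqueness statement and to find a barycenter.

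\smallskip
\emph{Step 1: Uniqueness.} A $\mu$-translation fixes $\supp\mu$ pointwise, so it maps $K$ to a solution. Conversely, let $S_L=\mu$. Choose $s\in\bbR$ such that $V(K[u_L+s])=V(K)$. Applying \eqref{eq-first} to this body, we get $\int(u_L+s-u_K)\,d\mu\geq0$. Since $|\partial L|=m$, \eqref{eq-vprime} gives $V(K)\geq V(L)+ms$, with equality only if $s=0$. Hence
\[
\int(u_L-u_K)\,d\mu\geq-ms\geq V(L)-V(K).
\]
Exchanging $K$ and $L$ gives the reverse inequality between the outer terms, so equality holds throughout. Thus $s=0$, and both sides of \eqref{eq-first} vanish. By Lemma \ref{lem-Mink}, $L$ is the image of $K$ under a $\mu$-translation.

By \eqref{eq-transl}, a $\mu$-translation changes $\cB_\mu$ by a constant, so it preserves the set of barycenters. If this set is one point, the transvection has a fixed point and is the identity.

\smallskip
\emph{Step 2: Asymptotic slopes.} Let $c$ be a unit speed ray from $o$, and put
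\[
f(\xi)=\lim_{s\to\infty}\frac{b_\xi(c(s))}s=\sup_{s>0}\frac{b_\xi(c(s))}s\in[-1,1].
\]
This function is lower semicontinuous. We claim that $\int f\,d\mu\geq0$. If equality holds, we claim further that there is a one-parameter group $\gamma_t$ of $\mu$-translations such that, for $\mu$-almost every $\xi$,
\begin{equation}\label{eq-slope}
b_\xi\circ\gamma_t=b_\xi+tf(\xi)\qquad\text{for all }t\in\bbR .
\end{equation}

Let $K\subset B(o,R)$. For $s>1$ choose $g_s\in G$ with $g_so=c(s)$. Then $u_{g_sK}\leq sf+R$ and $u_K\geq-R$. Hence $[K,g_sK]_{1/s}$ is contained in the compact set
\[
L_s=\{x:\ b_\xi(x)\leq u_K(\xi)+f(\xi)+2R/s\ \text{ for all }\xi\in\bX\}.
\]
By Theorem \ref{thm-BM}, $V(L_s)\geq V(K)$. The sets $L_s$ decrease, so $L=\bigcap_sL_s$ satisfies $V(L)\geq V(K)$. In particular, $L$ is an h-convex body, and $u_L\leq u_K+f$. By \eqref{eq-first},
\[
\int f\,d\mu\geq\int(u_L-u_K)\,d\mu\geq V(K)\log\frac{V(L)}{V(K)}\geq0 .
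\]
If $\int f\,d\mu=0$, then $f=u_L-u_K$ almost everywhere, and $L=\gamma_1K$ for a $\mu$-translation $\gamma_1$ by Lemma \ref{lem-Mink}. Now \eqref{eq-slope} follows from \eqref{eq-transl}.

\smallskip
\emph{Step 3: The barycenter.} Let $\mathcal T$ be the group generated by the $\mu$-translations that preserve $\cB_\mu$, and put
\[
\mathcal N(x)=\int|b_\xi(x)|\,d\mu(\xi).
\]
Choose points $x_j$ with $\cB_\mu(x_j)\to\inf\cB_\mu\in[-\infty,0]$. After moving each $x_j$ within its $\mathcal T$-orbit, we may assume that
\begin{equation}\label{eq-normal}
\mathcal N(x_j)\leq\mathcal N(\gamma x_j)+1\qquad\text{for all }\gamma\in\mathcal T .
\end{equation}
We show that the sequence $x_j$ is bounded. Any of its limit points is then a barycenter.

Otherwise, along a subsequence, $d_j=d(o,x_j)\to\infty$ and the unit speed geodesics $c_j$ from $o$ to $x_j$ converge to a ray $c$. Let $f$ be the function associated with $c$ in Step 2, and put $f_j(\xi)=b_\xi(x_j)/d_j\in[-1,1]$. By convexity, $f_j(\xi)\geq b_\xi(c_j(s))/s$ for $0<s\leq d_j$. Thus $\liminf f_j\geq f$ pointwise, and $\int(f-f_j)_+\,d\mu\to0$. On the other hand,
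\[
\limsup_{j\to\infty}\int f_j\,d\mu=\limsup_{j\to\infty}\frac{\cB_\mu(x_j)}{d_j}\leq0\leq\int f\,d\mu .
\]
It follows that $\int f\,d\mu=0$ and that $f_j\to f$ in $L^1(\mu)$.

The isometries $\gamma_t$ in \eqref{eq-slope} therefore exist and belong to $\mathcal T$. Taking $\gamma=\gamma_{-d_j}$ in \eqref{eq-normal}, we find
\[
d_j\int|f_j|\,d\mu\leq d_j\int|f_j-f|\,d\mu+1 .
\]
Hence $f=0$ almost everywhere. By lower semicontinuity, $f\leq0$ on $\supp\mu$. So $b_\xi\circ c\leq0$ for every $\xi\in\supp\mu$, which contradicts Assumption \ref{A-span}.
\end{proof}

\begin{thebibliography}{ACW21}

\bibitem[ACW21]{ACW21} B. Andrews, X. Chen and Y. Wei, \emph{Volume preserving flow and Alexandrov-Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. \textbf{23} (2021), 2467--2509.

\bibitem[Ass26]{Ass26} R. Assouline, \emph{Magnetic Brunn-Minkowski inequalities}, arXiv:2606.08626.

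\bibitem[AK24]{AK24} R. Assouline and B. Klartag, \emph{Horocyclic Brunn-Minkowski inequality}, Adv. Math. \textbf{436} (2024); arXiv:2208.09826.

\bibitem[BB17]{BB17} R. J. Berman and B. Berndtsson, \emph{The volume of K\"ahler-Einstein Fano varieties and convex bodies}, J. Reine Angew. Math. \textbf{723} (2017); numbering as in arXiv:1204.1308.

\bibitem[Ber98]{Ber98} B. Berndtsson, \emph{Prekopa's theorem and Kiselman's minimum principle for plurisubharmonic functions}, Math. Ann. \textbf{312} (1998), 785--792.

\bibitem[Ber09]{Ber09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem[Ber15]{Ber15} B. Berndtsson, \emph{A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry}, Invent. Math. \textbf{200} (2015), 149--200.

\bibitem[BH99]{BH99} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

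\bibitem[Che23]{Che23} L. Chen, \emph{Non-normalized solutions to the horospherical Minkowski problem}, arXiv:2301.01128.

\bibitem[Cor02]{Cor02} D. Cordero-Erausquin, \emph{Santal\'o's inequality on $\bbC^n$ by complex interpolation}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002), 767--772.

\bibitem[CMS01]{CMS01} D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. \textbf{146} (2001), 219--257.

\bibitem[CK25]{CK25} C. Criscitiello and J. Kim, \emph{Horospherically convex optimization on Hadamard manifolds. Part I: Analysis and algorithms}, arXiv:2505.16970.

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, Institut Fourier, 2012.

\bibitem[DHJ20]{DHJ20} F. Deng, J. Hu and W. Jiang, \emph{Curvature positivity of invariant direct images of Hermitian vector bundles}, arXiv:2009.01173.

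\bibitem[DZZ14]{DZZ14} F. Deng, H. Zhang and X. Zhou, \emph{Positivity of direct images of positively curved volume forms}, Math. Z. \textbf{278} (2014), 347--362.

\bibitem[DE86]{DE86} A. Douady and C. J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. \textbf{157} (1986), 23--48.

\bibitem[Ebe96]{Ebe96} P. B. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem[EGM09]{EGM09} J. M. Espinar, J. A. G\'alvez and P. Mira, \emph{Hypersurfaces in $\bbH^{n+1}$ and conformally invariant equations: the generalized Christoffel and Nirenberg problems}, J. Eur. Math. Soc. \textbf{11} (2009), 903--939.

\bibitem[HI77]{HI77} E. Heintze and H.-C. Im Hof, \emph{Geometry of horospheres}, J. Differential Geom. \textbf{12} (1977), 481--491.

\bibitem[Hir22]{Hir22} H. Hirai, \emph{Convex analysis on Hadamard spaces and scaling problems}, arXiv:2203.03193.

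\bibitem[HLX24]{HLX24} Y. Hu, H. Li and B. Xu, \emph{The horospherical $p$-Christoffel-Minkowski and prescribed $p$-shifted Weingarten curvature problems in hyperbolic space}, arXiv:2411.17345.

\bibitem[KLM09]{KLM09} M. Kapovich, B. Leeb and J. Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. \textbf{81} (2009), 297--354.

\bibitem[LWX23]{LWX23} H. Li, Y. Wan and B. Xu, \emph{The discrete horospherical $p$-Minkowski problem in hyperbolic space}, arXiv:2310.03516.

\bibitem[LX22]{LX22} H. Li and B. Xu, \emph{Hyperbolic $p$-sum and horospherical $p$-Brunn-Minkowski theory in hyperbolic space}, arXiv:2211.06875.

\bibitem[LW25]{LW25} T. Luo and Y. Wei, \emph{The horospherical $p$-Christoffel-Minkowski problem in hyperbolic space}, Nonlinear Anal. \textbf{257} (2025); arXiv:2411.17328.

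\bibitem[Sch14]{Sch14} R. Schneider, \emph{Convex bodies: the Brunn-Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[Zha26]{Zha26} X. Zhang, \emph{Modified support measures and Alexandrov-Fenchel type inequalities for nonsmooth h-convex bodies in hyperbolic space}, arXiv:2610.18761.

\end{thebibliography}

\end{document}
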